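\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bN{\mathbb N}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bE{\mathbb E}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\la{\lambda}
\def\ph{\varphi}
\def\de{\partial}
\def\lan{\langle}
\def\ran{\rangle}
\def\sym{{\rm sym}}
\def\dist{{\rm dist}}

\begin{document}

\title[Whitney extension on the Wasserstein space]
{Whitney extension theorems on the Wasserstein space\\ and smooth symmetric functions of many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP$ be the space of probability measures on the $d$-dimensional torus. A symmetric function of $N$ points of the torus is a function on the set of $N$-point empirical measures in $\cP$. We say that it satisfies mean field bounds if each derivative involving $n$ distinct points is $O(N^{-n})$.

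We prove that the functions satisfying mean field bounds are exactly the restrictions of smooth functions on $\cP$ whose Lions derivatives are bounded independently of $N$. For each $k$ there is a linear extension operator for which $9k$ derivatives of the datum control $k$ derivatives of the extension.

We also solve Whitney's extension problem for jets on arbitrary closed subsets of $\cP$. Whitney fields of infinite order always have smooth extensions. Those of order $s$ always have $C^k$ extensions if and only if $s\ge(d+1)(k-1)+2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X=\bR^d/\bZ^d$ and let $\cP$ be the set of probability measures on $X$, with the Wasserstein distance
$$
W(\mu,\nu)=\sup\big\{\lan\mu-\nu,f\ran:{\rm Lip}(f)\le1\big\}\ .
$$
A configuration $x\in X^N$ is determined, up to a permutation, by its empirical measure $\mu_x=\frac1N\sum_i\delta_{x_i}$. Every function $U$ on $\cP$ therefore restricts to a symmetric function
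$$
R_NU(x)=U(\mu_x)
$$
on $X^N$. Smoothness can be measured on either side of this correspondence.
\begin{enumerate}
\item[(i)] On $\cP$ one has the norms $\|U\|_k$, which bound the iterated Lions derivatives of $U$ and their derivatives in space, up to total order $k$ (Section \ref{generalities}).
\item[(ii)] On $X^N$ one has the {\it mean field norms}
$$
|u|_k=\max_{|\al|\le k}\,N^{n(\al)}\sup|\de^\al u|\ ,
$$
where $\al=(\al_1,\dots,\al_N)\in(\bN^d)^N$ and $n(\al)$ is the number of indices $i$ with $\al_i\ne0$.
\end{enumerate}

Bounds of the first kind are the usual hypotheses in the theory of the master equation \cite{CDLL,CD}. Bounds of the second kind are those obtained by working directly with $N$ particles, as in \cite{GM}. The chain rule gives $|R_NU|_k\le C\|U\|_k$, with $C$ independent of $N$. Our first problem is the converse:
\begin{equation}\tag{E}
\parbox{0.82\textwidth}{\it If $u_N\in C^\infty(X^N)$ is symmetric and $\sup_N|u_N|_k<\infty$ for every $k$, then $u_N=R_NU_N$, where $U_N\in C^\infty(\cP)$ and $\sup_N\|U_N\|_k<\infty$ for every $k$.}
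\end{equation}

This is the smooth form of the question whether every symmetric $N$-particle model is a mean field model. That question is raised for games in \cite{YH}, and answered there in the Lipschitz category. The following is known.
\begin{enumerate}
\item[(a)] For fixed $N$, a smooth symmetric function is a smooth function of finitely many moments of $\mu_x$ \cite{Gl,Sch}. With finite smoothness, the order of differentiability is divided by $N$ \cite{Bar}; see also \cite{CCL}.
\item[(b)] For continuous functions, the passage to $\cP$ as $N\to\infty$ is due to Lions \cite{Li}; see also \cite{Ber,ZB}. Lipschitz functions extend exactly, with the same constant \cite{McS}, and so do law invariant Lipschitz maps on $L^2$ \cite{CSS}.
\item[(c)] For a function already given on the whole Wasserstein space, second order regularity can be deduced from uniform bounds on its restrictions \cite{GM}.
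\item[(d)] The lift $\mu\mapsto\int u\,d\mu^{\otimes N}$, used for instance in \cite{CDJS}, satisfies uniform bounds, but in general it does not agree with $u$ on empirical measures.
\end{enumerate}

We know of no earlier exact extension theorem with bounds, uniform in $N$, on Lions derivatives of order two or more.

\begin{theorem}\label{main}
For all $k,N\ge1$ there is a linear operator $\cE_{k,N}$ from $C^{9k}_\sym(X^N)$ to $C^k(\cP)$, mapping smooth functions to smooth functions, such that
$$
R_N\cE_{k,N}u=u\ ,\qquad \|\cE_{k,N}u\|_k\le C\,|u|_{9k}\ ,
$$
where $C$ depends only on $d$ and $k$. Moreover, Property {\rm(E)} holds.
\end{theorem}

We do not claim that the factor $9$ is optimal, and we do not know whether any loss is necessary here. Being linear and bounded, $\cE_{k,N}$ commutes with differentiation in parameters. So the theorem also applies to the cost $F(x_0;x_1,\dots,x_N)$ of a player facing $N$ indistinguishable opponents, and writes it as a regular function of $x_0$ and $\mu_x$.

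Another consequence concerns functions of eigenvalues. For matrices of a fixed size, such functions inherit the differentiability of the underlying symmetric function \cite{Sy}. The point of the next statement is that its constant does not depend on the size.

\begin{corollary}\label{unitary}
Let $d=1$ and $u\in C^{18k}_\sym(X^N)$. For $g\in{\rm U}_N$ with eigenvalues $e^{2\pi ix_j}$, set $F(g)=u(x)$. Then $F$ is of class $C^k$ and, for all left-invariant vector fields $A_1,\dots,A_k\in\mathfrak u_N$,
$$
|A_1\cdots A_kF|\le C_k\,|u|_{18k}\prod_{j=1}^k\Big(\frac1N{\rm tr}\,|A_j|^k\Big)^{1/k}\ .
$$
\end{corollary}

Our second problem is the analogue on $\cP$ of Whitney's theorem \cite{Wh} for an arbitrary closed set $E\ne\emptyset$. Suppose that symmetric functions $f_n(a)\in C^\infty(X^n)$ are given for $a\in E$ and $0\le n<s$, where $f_0(a)\in\bR$. Form the Taylor polynomials
\begin{equation}\label{Ta}
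T_a(\mu)=\sum_{n<s}\frac1{n!}\big\lan(\mu-a)^{\otimes n},f_n(a)\big\ran\ .
\end{equation}
With $D_\mu$ denoting the Lions derivative, we call $(f_n)$ a {\it Whitney field of order $s$} if
\begin{enumerate}
\item[(W1)] each set $\{f_n(a):a\in E\}$ is bounded in $C^\infty(X^n)$;
\item[(W2)] there is $M$ such that $\sup_{y}|D_\mu^n(T_a-T_b)(b;y)|\le M\,W(a,b)^{s-n}$ for all $a,b\in E$ and $0\le n<s$.
\end{enumerate}
A field of {\it infinite order} is a sequence $(f_n)_{n\ge0}$ whose truncations are all Whitney fields. By Taylor's formula, the linear functional derivatives of any $U\in C^\infty(\cP)$ form such a field.

In $\bR^n$, fields of order $s$ have extensions of class $C^{s-1,1}$, with constants growing polynomially in $n$ \cite{Ch}. In Hilbert space the theorem holds for $C^{1,1}$ and fails for $C^3$ \cite{We}. We have found no version of it for $\cP$ in the literature. Set
$$
w(0)=0\ ,\qquad w(k)=(d+1)(k-1)+1\quad(k\ge1)\ .
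$$

\begin{theorem}\label{whitney}
Let $k,s\ge1$ be integers.
\begin{enumerate}
\item[\rm(i)] If $s>w(k)$, then for every Whitney field of order $s$ on a closed set $E$ there is $U\in C^k(\cP)$ which has the same derivatives as $T_a$ at $a$, up to order $k$, for every $a\in E$.
\item[\rm(ii)] If $s\le w(k)$, there are a closed set $E$ and a Whitney field of order $s$ on $E$ such that no $U\in C^k(\cP)$ satisfies $U=f_0$ on $E$.
\item[\rm(iii)] For every Whitney field of infinite order there is $U\in C^\infty(\cP)$ which has all the prescribed derivatives on $E$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is not a case of Theorem \ref{whitney}. A function on empirical measures does not determine a jet, because one cannot differentiate it by splitting a particle. Note also that the loss in Theorem \ref{main} does not depend on $d$.

We now describe the proofs. Theorem \ref{main} is proved in two steps. In Section \ref{development} we show that the lift in (d) is an extension up to an error of order $1/N$ in every mean field norm. Iterating, we obtain an extension up to an error of order $N^{-m}$, for any $m$. This is the iterated bootstrap of \cite{HM}; related expansions are in \cite{CST}. It remains to extend the error exactly, and for this we can afford constants which grow like a power of $N$.

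That second step occupies Section \ref{clusters}. Among $16dN$ shifted grids, most stay away from all $N$ particles. Such a grid splits the configuration into clusters, and reduces the symmetric group to the product of the symmetric groups of the clusters. The Taylor polynomial of $u$ at the centres of the cells is then a polynomial of bounded degree in the moments of the clusters, so it is defined on all of $\cP$. We patch these polynomials together and repeat the construction on finer grids.

The combination of a formal development with a treatment of the remainder by slices and partitions of unity is a technique used for spherical transforms in \cite{ADR,FRY}. Random partitions are used for Lipschitz extension in \cite{LN}.

Theorem \ref{whitney} is proved in Section \ref{fields}. We regularise an envelope of McShane's type by projecting measures on a grid and perturbing their weights, as in \cite{MZ}. The perturbation is chosen so as to give the exponent $w(k)$. Lindeberg's replacement argument shows that this exponent cannot be improved.

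\section{Generalities on smooth functions of a measure}\label{generalities}

Unless otherwise stated, $C$ denotes a constant depending only on $d$ and on the orders of differentiation involved. In particular it does not depend on $N$.

\subsection{Derivatives and norms}\quad

A {\it list} is a sequence $\be=(\be_1,\dots,\be_n)$, $n\ge0$, of nonzero multi-indices in $\bN^d$. We set $n(\be)=n$, $|\be|=\sum|\be_j|$, and $\de^\be=\de_{y_1}^{\be_1}\cdots\de_{y_n}^{\be_n}$ on $X^n$. A {\it cylinder function} is a function
$$
U(\mu)=\Phi\big(\lan\mu,g_1\ran,\dots,\lan\mu,g_m\ran\big)\ ,\qquad \Phi\in C^\infty(\bR^m)\ ,\quad g_i\in C^\infty(X)\ .
$$
For $y\in X^n$, its derivatives are
\begin{equation}\label{Dbeta}
D^\be U(\mu;y)=\sum_{i_1,\dots,i_n}(\de_{i_1}\cdots\de_{i_n}\Phi)\;\de^{\be_1}g_{i_1}(y_1)\cdots\de^{\be_n}g_{i_n}(y_n)\ ,
\end{equation}
with $D^\emptyset U=U$. The lists with all $|\be_j|=1$ give the components of $D_\mu^nU$, and the other lists give their derivatives in $y$. The identity
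\begin{equation}\label{intrinsic}
D^{(\be,\ga)}U(\mu;y,z)=\de_z^\ga\,\frac d{dt}_{|_{t=0^+}}D^\be U\big((1-t)\mu+t\delta_z;y\big)
\end{equation}
shows that $D^\be U(\mu;\cdot)$ depends only on the values of $U$ near $\mu$. We set
$$
\|U\|_k=\max_{|\be|\le k}\,\sup_{\mu,y}|D^\be U(\mu;y)|\ .
$$

Let $C^k(\cP)$ be the completion of the cylinder functions in this norm, and $C^\infty(\cP)=\bigcap_kC^k(\cP)$. Formula \eqref{intrinsic} passes to the limit, so $C^k(\cP)$ is a space of functions on $\cP$. Their derivatives are continuous on the compact spaces $\cP\times X^n$.

If $\be_I$ denotes the sublist indexed by $I\subset\{1,\dots,n\}$, the Leibniz and chain rules read
\begin{equation}\label{rules}
D^\be(UV)=\sum_ID^{\be_I}U\,D^{\be_{I^c}}V\ ,\qquad
D^\be\eta(U)=\sum_\pi\eta^{(|\pi|)}(U)\prod_{I\in\pi}D^{\be_I}U\ ,
\end{equation}
where $\pi$ ranges over the partitions of $\{1,\dots,n\}$.

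\subsection{Polynomials}\quad

If $g\in C^k(X^p)$ is symmetric, approximation by trigonometric polynomials shows that $\mu\mapsto\lan\mu^{\otimes p},g\ran$ is in $C^k(\cP)$. For $n=n(\be)\le p$,
\begin{equation}\label{poly}
D^\be\lan\mu^{\otimes p},g\ran=p(p-1)\cdots(p-n+1)\,\big\lan\mu^{\otimes(p-n)},\de^\be g(y,\cdot)\big\ran\ ,
\end{equation}
and the derivatives with $n>p$ vanish. An arbitrary $g$ can be replaced by its symmetrisation.

\begin{lemma}\label{mobius}
There is a linear map $\Lambda:C^k(X^p)\to C^k(\cP)$, the same for every $k$, such that
$$
\Lambda g(\mu_x)=\sum_{i_1,\dots,i_p\ {\rm distinct}}g(x_{i_1},\dots,x_{i_p})\quad(x\in X^N)\ ,\qquad
\|\Lambda g\|_k\le C_{p,k}N^p\|g\|_{C^k}\ .
$$
If $g$ is a finite sum of tensor products of smooth functions, then $\Lambda g$ is a cylinder function.
\end{lemma}

\begin{proof}
For a partition $\pi$ of $\{1,\dots,p\}$, let $g_\pi$ be the function on $X^{|\pi|}$ obtained by identifying the variables in each block. Set
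$$
\Lambda g(\mu)=\sum_\pi\Big(\prod_{I\in\pi}(-1)^{|I|-1}(|I|-1)!\Big)N^{|\pi|}\lan\mu^{\otimes|\pi|},g_\pi\ran\ .
$$
The identity is M\"obius inversion in the lattice of partitions \cite{Ro}. The estimate follows from \eqref{poly}.
\end{proof}

Taking $p=N$, we see that $Lu=\Lambda u/N!$ extends every symmetric $u$, with a constant that depends on $N$:
\begin{equation}\label{crude}
R_NLu=u\ ,\qquad\|Lu\|_k\le C(k,N)\,|u|_k\ .
\end{equation}

\subsection{Restriction to empirical measures}\quad

From now on we write $R$ for $R_N$.

\begin{lemma}\label{restriction}
Let $U\in C^k(\cP)$. Suppose that $|\al|\le k$ and that the nonzero entries of $\al$ are $\al_1,\dots,\al_n$. Then
$$
\big|N^n\de^\al RU(x)-D^{(\al_1,\dots,\al_n)}U(\mu_x;x_1,\dots,x_n)\big|\le CN^{-1}\|U\|_k\ .
$$
In particular, $|RU|_k\le C\|U\|_k$.
\end{lemma}

\begin{proof}
Apply a derivative in $x_i$ to $D^\be U(\mu_x;x_{i_1},\dots,x_{i_m})$. It either falls on an argument $x_{i_j}$ with $i_j=i$, or it falls on $\mu_x$. In the second case it adds an entry to the list and produces a factor $1/N$. Hence $\de^\al RU$ is a sum of at most $C$ terms $N^{-n(\be)}D^\be U$ with $|\be|=|\al|$. Exactly one of them has $n(\be)=n$, namely the one in the statement. All the others have $n(\be)>n$.
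\end{proof}

Since $n(\al)\le n(\ga)+n(\al-\ga)$ for $\ga\le\al$, the mean field norms obey the usual Leibniz estimate $|uv|_l\le C\sum_{i\le l}|u|_i|v|_{l-i}$.

\section{Developments in powers of $1/N$}\label{development}

For $u$ symmetric on $X^N$, set
$$
Hu(\mu)=\lan\mu^{\otimes N},u\ran\ ,\qquad \Gamma u=u-RHu\ .
$$
By \eqref{poly}, $\|Hu\|_k\le|u|_k$, and $\Gamma$ preserves each space $C^k_\sym(X^N)$. The aim of this section is the following estimate.

\begin{proposition}\label{Gamma}
For $u\in C^{k+2}_\sym(X^N)$ we have $|\Gamma u|_k\le CN^{-1}|u|_{k+2}$.
\end{proposition}

We first compare sampling with and without replacement.

\begin{lemma}\label{urn}
Let $v\in C^2_\sym(X^p)$, and suppose that its second derivatives in two distinct particles are bounded by $A$. Then $|\lan\mu_x^{\otimes p},v\ran-v(x)|\le d^2pA$ for every $x\in X^p$.
\end{lemma}

\begin{proof}
Let $(Y_1,\dots,Y_p)$ be a uniformly random rearrangement of $x$. Let $Z_1,\dots,Z_p$ have law $\mu_x$, and be independent of each other and of $Y$. Set
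$$
e_j=\bE\,v(Y_1,\dots,Y_j,Z_{j+1},\dots,Z_p)\ .
$$
Then $e_1=\lan\mu_x^{\otimes p},v\ran$ and $e_p=v(x)$.

Condition on the first $j$ indices drawn. With probability $1-j/p$, the variable $Z_{j+1}$ is drawn from the remaining indices, as $Y_{j+1}$ is. Otherwise it repeats one of $Y_1,\dots,Y_j$. Put $\tilde v(a,b)=v(a,b,Y_2,\dots,Y_j,Z_{j+2},\dots,Z_p)$, $a=Y_1$ and $b=Y_{j+1}$. The symmetry of $v$, and the invariance of the joint law under the exchange of $a$ and $b$, give
$$
\begin{aligned}
e_j-e_{j+1}&=\frac jp\,\bE\big[\tilde v(a,a)-\tilde v(a,b)\big]\\
&=\frac j{2p}\,\bE\big[\tilde v(a,a)-\tilde v(a,b)-\tilde v(b,a)+\tilde v(b,b)\big]\ .
\end{aligned}
$$
The last double difference is at most $d^2A$ in absolute value. It remains to sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Gamma}]
Let $|\al|\le k$. By symmetry we may assume that its nonzero entries are $\al_1,\dots,\al_n$. Fix $x$, and set
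$$
p=N-n\ ,\qquad x'=(x_{n+1},\dots,x_N)\ ,\qquad v=N^n\de^\al u(x_1,\dots,x_n,\cdot)\ .
$$
Then $v$ is symmetric on $X^p$ and bounded by $|u|_k$. Its first derivatives are bounded by $|u|_{k+1}/N$, and its second derivatives in distinct particles by $|u|_{k+2}/N^2$.

Since $N(N-1)\cdots(N-n+1)N^{-n}=1+O(1/N)$, Lemma \ref{restriction} and \eqref{poly} give
$$
\big|N^n\de^\al RHu(x)-\lan\mu_x^{\otimes p},v\ran\big|\le CN^{-1}|u|_k\ .
$$
This settles the case $p=0$. If $p>0$, then $W(\mu_x,\mu_{x'})\le C/N$. Replacing the $p$ factors one at a time, we find
$$
\big|\lan\mu_x^{\otimes p}-\mu_{x'}^{\otimes p},v\ran\big|\le CpN^{-2}|u|_{k+1}\ .
$$
Finally, by Lemma \ref{urn}, $\lan\mu_{x'}^{\otimes p},v\ran$ differs from $v(x')=N^n\de^\al u(x)$ by at most $CpN^{-2}|u|_{k+2}$.
\end{proof}

Iteration gives, for every $m$,
\begin{equation}\label{expansion}
u=R\Big(\sum_{j<m}H\Gamma^ju\Big)+\Gamma^mu\ ,\qquad|\Gamma^ju|_k\le C_{j,k}N^{-j}|u|_{k+2j}\ .
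\end{equation}

\section{Extending the remainder: reduction to clusters}\label{clusters}

This section is devoted to an exact extension whose norm grows polynomially in $N$.

\begin{proposition}\label{rough}
For $k,N\ge1$ there is a linear operator $\cE'_k$ from $C^{3k}_\sym(X^N)$ to $C^k(\cP)$, mapping smooth functions to smooth functions, such that
$$
R\cE'_kv=v\ ,\qquad\|\cE'_kv\|_k\le CN^{3k}|v|_{3k}\ .
$$
\end{proposition}

For $N=1$ we take $\cE'_k=H$. So let $N\ge2$. We first work at a single scale $\rho$, where $1/\rho$ is an integer not less than 2, and we set
$$
K=N^2/\rho\ .
$$
The constants below do not depend on $\rho$.

\subsection{Shifted grids and partitions of unity}\quad

Let $B=16dN$ and $\epsilon=\rho/B$. For $t=0,\dots,B-1$, the $t$-th {\it grid} is the set of $y\in X$ which have some coordinate in $t\epsilon+\rho\bZ$. Its complement is a union of open cubes $Q$ of side $\rho$, with centres $z_Q$. Starting from cutoffs in one variable, we construct smooth functions with values in $[0,1]$ as follows:
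\begin{enumerate}
\item[(i)] $\omega_t$ equals 1 at distance $\le\epsilon/4$ from the grid, and 0 at distance $\ge\epsilon/2$;
\item[(ii)] $\chi_Q$ has compact support in $Q$, and equals 1 at the points of $Q$ at distance $\ge\epsilon/4$ from the grid;
\item[(iii)] their derivatives of order $l$ are bounded by $C(N/\rho)^l$.
\end{enumerate}

Fix a smooth function $\eta:\bR\to[0,1]$ which equals 1 on $(-\infty,\frac18]$ and 0 on $[\frac14,\infty)$. Each point of $X$ satisfies $\omega_t>0$ for at most $d$ values of $t$. Hence $\sum_tN\lan\mu,\omega_t\ran\le dN$, and $N\lan\mu,\omega_t\ran>\frac18$ for at most $B/2$ values of $t$. So the mean $\bar\theta$ of the $B$ functions $\theta_t(\mu)=\eta\big(N\lan\mu,\omega_t\ran\big)$ is at least $\frac12$ on all of $\cP$.

The cylinder functions $\ph_t=\theta_t/(B\bar\theta)$ have sum 1. By (iii) and \eqref{rules},
\begin{equation}\label{phi}
\|\ph_t\|_l\le CB^{-1}K^l\ .
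\end{equation}

Now fix $t$. An {\it occupation vector} is a family $m=(m_Q)$ of nonnegative integers with sum $N$, indexed by the cubes of the $t$-th grid. Set
$$
\Omega_{t,m}=\eta(q_m)\ ,\qquad q_m(\mu)=\sum_Q\big(N\lan\mu,\chi_Q\ran-m_Q\big)^2\ .
$$
Distinct occupation vectors are at Euclidean distance at least $\sqrt2$. Therefore the closed sets $\{q_m\le\frac14\}$, which contain the supports of the $\Omega_{t,m}$, are disjoint.

The only nonzero derivatives of $q_m$ of positive order are
$$
2N\sum_Q\big(N\lan\mu,\chi_Q\ran-m_Q\big)\de^{\be_1}\chi_Q(y_1)\ ,\qquad
2N^2\sum_Q\de^{\be_1}\chi_Q(y_1)\,\de^{\be_2}\chi_Q(y_2)\ .
$$
In each sum at most one term is nonzero. So they are bounded by $CK^{|\be|}$ on $\{q_m\le\frac14\}$, and
\begin{equation}\label{Omega}
\|\Omega_{t,m}\|_l\le CK^l\ .
\end{equation}

\subsection{Approximate extension at one scale}\quad

\begin{lemma}\label{onescale}
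Given $r\ge1$, there is a linear map $S_\rho$ from $C^r_\sym(X^N)$ to the cylinder functions such that, for $0\le l\le r$,
\begin{align}
\|S_\rho u\|_l&\le CK^l\max_{j<r}\rho^j|u|_j\ ,\label{S1}\\
|u-RS_\rho u|_l&\le CK^l\rho^r|u|_r\ .\label{S2}
\end{align}
\end{lemma}

\begin{proof}
Given $t$ and $m$, let $a\in X^N$ be a configuration with $m_Q$ particles at $z_Q$ for each $Q$. For a list $\be$ of length $p$ with $|\be|<r$, and cubes $Q_1,\dots,Q_p$, set
$$
c_\be(Q_1,\dots,Q_p)=\de_{x_{i_1}}^{\be_1}\cdots\de_{x_{i_p}}^{\be_p}u(a)\ ,
$$
where $i_1,\dots,i_p$ are distinct indices with $a_{i_j}=z_{Q_j}$. If there are no such indices, set $c_\be=0$. Since $u$ is symmetric, this number depends neither on the ordering of $a$ nor on the choice of the indices. It is bounded by $N^{-p}|u|_{|\be|}$. Define
$$
\begin{aligned}
g_\be(y)&=\sum_{Q_1,\dots,Q_p}c_\be(Q_1,\dots,Q_p)\prod_{j=1}^p\chi_{Q_j}(y_j)\frac{(y_j-z_{Q_j})^{\be_j}}{\be_j!}\ ,\\
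P_{t,m}&=\sum_{|\be|<r}\frac1{n(\be)!}\,\Lambda g_\be\ ,\qquad
S_\rho u=\sum_t\ph_t\sum_m\Omega_{t,m}P_{t,m}\ .
\end{aligned}
$$
The empty list contributes the constant $u(a)$ to $P_{t,m}$.

The summands of $g_\be$ have disjoint supports, so that
$$
\|g_\be\|_{C^l}\le CN^{-p}\rho^{|\be|}|u|_{|\be|}(N/\rho)^l\ .
$$
By Lemma \ref{mobius}, $\|P_{t,m}\|_l\le CK^l\max_{j<r}\rho^j|u|_j$. Now \eqref{S1} follows from \eqref{phi}, \eqref{Omega} and the disjointness of the supports of the $\Omega_{t,m}$ for fixed $t$.

To prove \eqref{S2}, write
$$
u-RS_\rho u=\sum_t(R\ph_t)\,e_t\ ,\qquad e_t=u-R\Big(\sum_m\Omega_{t,m}P_{t,m}\Big)\ .
$$
The support of $R\ph_t$ lies in the open set $O_t=\{x:\sum_i\omega_t(x_i)<1\}$. If $x\in O_t$, every $x_i$ is at distance greater than $\epsilon/4$ from the grid. So it lies in a cube $Q(i)$, and $\chi_{Q(i)}(x_i)=1$. Thus $N\lan\mu_x,\chi_Q\ran$ is the number $m_Q$ of particles in $Q$. We have $\Omega_{t,m}(\mu_x)=1$ for this $m$, and the other $\Omega_{t,m'}$ vanish at $\mu_x$.

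Order $a$ so that $a_i=z_{Q(i)}$. By Lemma \ref{mobius},
$$
P_{t,m}(\mu_x)=\sum_{|\al|<r}\de^\al u(a)\frac{(x-a)^\al}{\al!}\ ,
$$
because each $\al$ with $n(\al)=p$ arises from exactly $p!$ pairs $\big(\be,(i_1,\dots,i_p)\big)$. The same identities hold, with the same $a$, in a neighbourhood of $x$. There $e_t$ is the remainder in Taylor's formula for $u$ at $a$. Hence, for $|\al|\le r$,
$$
N^{n(\al)}|\de^\al e_t(x)|\le\rho^{r-|\al|}\,|u|_r\sum_{|\ga|=r-|\al|}N^{n(\al)-n(\al+\ga)}\le C\rho^{r-|\al|}|u|_r\ .
$$
The last inequality holds because at most $CN^j$ of the $\ga$ in the sum have $n(\al+\ga)=n(\al)+j$.

By \eqref{phi} and Lemma \ref{restriction}, $|R\ph_t|_l\le CB^{-1}K^l$. Since $1/\rho\le K$, the Leibniz estimate gives \eqref{S2}.
\end{proof}

\subsection{Iteration over the scales}\quad

\begin{proof}[Proof of Proposition \ref{rough}]
Take $r=3k$, and let $C_0\ge1$ be a constant for which \eqref{S1} and \eqref{S2} hold. Fix an integer $M_0\ge2C_0$, and set
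$$
\la=\frac1{M_0N^3}\ ,\qquad\rho_j=\frac{\la^{j-1}}N\ ,\qquad K_j=\frac{N^2}{\rho_j}\qquad(j\ge1)\ .
$$
Define $v_0=v$ and $v_j=v_{j-1}-RS_{\rho_j}v_{j-1}$. These functions are in $C^r_\sym(X^N)$.

By \eqref{S2} with $l=r$, we have $|v_j|_r\le C_0N^{6k}|v_{j-1}|_r$. Since $C_0N^{6k}\la^{2k}\le\frac12$, it follows that
\begin{equation}\label{growth}
\rho_j^{2k}|v_{j-1}|_r\le2^{1-j}N^{-2k}|v|_r\ .
\end{equation}

By \eqref{S1}, $\|S_{\rho_1}v\|_k\le C_0N^{3k}|v|_r$. For $j\ge1$ we have $\rho_{j+1}K_j=\la N^2\le1$. So \eqref{S2} gives $\rho_{j+1}^l|v_j|_l\le C_0\rho_j^{3k}|v_{j-1}|_r$ for all $l\le r$. Then \eqref{S1} and \eqref{growth} yield
$$
\|S_{\rho_{j+1}}v_j\|_k\le C_0^2\Big(\frac{N^2}\la\Big)^k\rho_j^{2k}|v_{j-1}|_r\le C\,2^{-j}N^{3k}|v|_r\ .
$$
Likewise, \eqref{S2} and \eqref{growth} yield $|v_j|_k\le C_02^{1-j}|v|_r$.

Choose $J$, depending on $d$, $k$ and $N$ but not on $v$, so that $C(k,N)C_02^{1-J}\le1$, where $C(k,N)$ is the constant in \eqref{crude}. Then
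$$
\cE'_kv=\sum_{j=1}^JS_{\rho_j}v_{j-1}+Lv_J
$$
restricts to $v$ and satisfies the stated bound. If $v$ is smooth, so is every term.
\end{proof}

\section{Property (E) and functions of eigenvalues}

\begin{proof}[Proof of Theorem \ref{main}]
Set
$$
\cE_{k,N}u=\sum_{j<3k}H\Gamma^ju+\cE'_k\Gamma^{3k}u\ .
$$
By \eqref{expansion} and Proposition \ref{rough}, this function restricts to $u$, and
$$
\|\cE_{k,N}u\|_k\le C|u|_{7k}+CN^{3k}|\Gamma^{3k}u|_{3k}\le C|u|_{9k}\ .
$$

Now let $(u_N)$ be as in (E). Taking one more term in the development, we obtain smooth extensions
$$
U_N^{(k)}=\sum_{j\le3k}H\Gamma^ju_N+\cE'_k\Gamma^{3k+1}u_N\ .
$$
They satisfy $\|U_N^{(k)}-Hu_N\|_k\le A_k/N$, with $A_k$ independent of $N$. Let $k(N)$ tend to infinity so slowly that $A_{k(N)}\le N$ for large $N$, and put $U_N=U_N^{(k(N))}$. For each $l$, we have $\|U_N\|_l\le|u_N|_l+1$ for all but finitely many $N$. The remaining $U_N$ are smooth, so $\sup_N\|U_N\|_l<\infty$.
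\end{proof}

\begin{proof}[Proof of Corollary \ref{unitary}]
Let $\sigma_g=\mu_x$ be the spectral measure of $g$, so that $F(g)=U(\sigma_g)$ with $U=\cE_{2k,N}u$. By density, it suffices to prove the estimate for cylinder functions $U$, with $\|U\|_{2k}$ in place of $|u|_{18k}$.

Let $\tau=N^{-1}{\rm tr}$. Then $\lan\sigma_g,f\ran=\sum_m\hat f(m)\tau(g^m)$. For $I\subset\{1,\dots,k\}$, let $A_I$ be the ordered product of the vector fields $A_j$, $j\in I$. Then $A_I\tau(g^m)$ is a sum of $|m|^{|I|}$ signed normalised traces of words in $g^{\pm1}$ and these $A_j$. By H\"older's inequality,
$$
|A_I\tau(g^m)|\le|m|^{|I|}\prod_{j\in I}\tau\big(|A_j|^k\big)^{1/k}\ .
$$

Let $\kappa_n=\sum(\de_{i_1}\cdots\de_{i_n}\Phi)\,g_{i_1}\otimes\cdots\otimes g_{i_n}$ be the kernel in \eqref{Dbeta} at $\mu=\sigma_g$, so that $\de^\be\kappa_n=D^\be U(\sigma_g;\cdot)$. The chain rule gives
$$
A_1\cdots A_k\,U(\sigma_g)=\sum_\pi\ \sum_{m\in(\bZ\setminus\{0\})^\pi}\hat\kappa_{|\pi|}(m)\prod_{I\in\pi}A_I\tau(g^{m_I})\ ,
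$$
where $\pi$ ranges over the partitions of $\{1,\dots,k\}$. The list $\be=(|I|+1)_{I\in\pi}$ has $|\be|\le2k$. By the Cauchy--Schwarz inequality and Parseval's identity,
$$
\sum_m|\hat\kappa_{|\pi|}(m)|\prod_{I\in\pi}|m_I|^{|I|}\le C\|\de^\be\kappa_{|\pi|}\|_{L^2}\le C\|U\|_{2k}\ .\qedhere
$$
\end{proof}

\section{Whitney fields on arbitrary closed sets}\label{fields}

Fix a Whitney field of order $s$ on $E$. Until Subsection \ref{counter}, constants may also depend on $s$ and on the bounds in (W1) and (W2).

\subsection{An envelope of the Taylor polynomials}\quad

Let $\cM$ be the affine space of signed measures on $X$ of total mass 1. For $\sigma$ of mass zero, set $\|\sigma\|=\sup\{\lan\sigma,f\ran:{\rm Lip}(f)\le1\}$. This extends the distance $W$ to $\cM$, and \eqref{Ta} defines $T_a$ on $\cM$.

\begin{lemma}\label{envelope}
There is a function $G$ on $\cM$ with the following property. For every $b\in E$ and $r>0$, on the ball $\|\xi-b\|\le r$ the function $G-T_b$ is bounded by $Cr^s$ and has Lipschitz constant at most $Cr^{s-1}$.
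\end{lemma}

\begin{proof}
Applying the definition of the norm in one variable at a time, we have
\begin{equation}\label{multilinear}
|\lan\sigma_1\otimes\cdots\otimes\sigma_n,p\ran|\le C\max_{|\be_1|=\cdots=|\be_n|=1}\sup|\de^\be p|\ \prod_j\|\sigma_j\|
\end{equation}
for measures $\sigma_j$ of mass zero. Expand the polynomial $T_a-T_b$ in powers of $\xi-b$, and use (W2) and \eqref{multilinear}. On the ball $\|\xi-b\|\le r$ we obtain
\begin{equation}\label{difference}
|T_a-T_b|\le C(\|a-b\|+r)^s\ ,\qquad{\rm Lip}(T_a-T_b)\le C(\|a-b\|+r)^{s-1}\ .
\end{equation}
In particular, there is $M'>0$ such that
$$
|T_a(\xi)-T_b(\xi)|\le\frac{M'}2\big(\|\xi-a\|^s+2^s\|\xi-b\|^s\big)
$$
for all $a,b\in E$ and $\xi\in\cM$. Define
$$
G(\xi)=\inf_{a\in E}\big(T_a(\xi)+M'\|\xi-a\|^s\big)\ .
$$

Let $\|\xi-b\|\le r$. The term $a=b$ is at most $T_b(\xi)+M'r^s$. The general term is at least
$$
T_b(\xi)+\frac{M'}2\big(\|\xi-a\|^s-2^sr^s\big)\ .
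$$
This proves the bound on $|G-T_b|$. It also shows that the terms with $\|\xi-a\|>4r$ can be omitted. So, on the whole ball, the infimum can be restricted to $\|a-b\|\le5r$. By \eqref{difference}, $G-T_b$ is then an infimum of functions with Lipschitz constant at most $Cr^{s-1}$.
\end{proof}

\subsection{Regularisation of Lipschitz functions}\quad

Choose $\psi\in C_c^\infty(\bR^d)$ such that $\sum_{c\in\bZ^d}p(c)\psi(y-c)=p(y)$ for all polynomials $p$ of degree less than $2s$. In one variable, such a function is obtained by gluing the Lagrange interpolants at $2s$ consecutive integers with a smooth partition of unity invariant under integer translations. In general we take tensor products.

Let $h=2^{-j}$, $j\ge1$. For each {\it node} $c\in(h\bZ/\bZ)^d$, let $\psi_c$ be the periodisation of $\psi\big((y-c)/h\big)$. Set
$$
If=\sum_cf(c)\psi_c\ ,\qquad\Pi\mu=\sum_c\lan\mu,\psi_c\ran\delta_c\in\cM\ ,
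$$
so that $\lan\Pi\mu,f\ran=\lan\mu,If\ran$. Taylor's formula gives $|If-f|\le Ch\,{\rm Lip}(f)$, and $\|I^{\otimes p}g-g\|_{C^s}\le Ch^s\|g\|_{C^{2s}}$ on $X^p$ for $p<s$.

By (W1), $T_b$ is a sum of polynomials $\lan\mu^{\otimes p},g\ran$ with $p<s$ and $g$ bounded in $C^{2s}$. Hence, for $\mu\in\cP$ and $b\in E$,
\begin{equation}\label{projection}
\|\Pi\mu-\mu\|\le Ch\ ,\qquad\|T_b\circ\Pi-T_b\|_s\le Ch^s\ .
\end{equation}

For each of the $dh^{-d}$ edges $e$ of the lattice of nodes, let $\sigma_e$ be the difference of the Dirac masses at its endpoints. Then $\|\sigma_e\|\le h$. Let the $\zeta_e$ be independent random variables with a fixed smooth density supported in $[-1,1]$, and set
$$
Z=h^d\sum_e\zeta_e\sigma_e\ ,\qquad\text{so that}\quad\|Z\|\le dh\ .
$$
For a continuous function $F$ on $\cM$ and $i=1,\dots,s$, define
$$
A_iF(\mu)=\bE\,F(\Pi\mu+iZ)\ .
$$
The $\sigma_e$ span the space of measures of mass zero on the nodes, so $Z$ has a smooth compactly supported density on that space. Therefore $A_iF$ is a cylinder function. Fix $C_1$ such that $\|\Pi\mu+iZ-\mu\|\le(C_1-1)h$ in all cases.

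\begin{lemma}\label{smoothing}
Suppose that $F$ has Lipschitz constant at most $\ell$ on the ball of radius $C_1h$ about $\mu\in\cP$. Then, for every nonempty list $\be$,
$$
|D^\be A_iF(\mu;y)|\le C\ell\,h^{1-w(|\be|)}\ .
$$
\end{lemma}

\begin{proof}
Let $n=n(\be)$. By \eqref{Dbeta}, we must estimate the $n$-th derivative of $\tilde F(\xi)=\bE F(\xi+iZ)$ at $\Pi\mu$, in the directions
$$
\tau_q=\sum_c\de^{\be_q}\psi_c(y_q)\,\delta_c\qquad(q=1,\dots,n)\ .
$$
Each $\tau_q$ has mass zero. It is carried by nodes within distance $Ch$ of $y_q$, with coefficients $O(h^{-|\be_q|})$. So it is a combination of at most $C$ of the $\sigma_e$, with coefficients $O(h^{-|\be_q|})$.

Translating $\xi$ by $t\sigma_e$ amounts to translating $\zeta_e$ by $t/(ih^d)$. Thus $n-1$ derivatives of $\tilde F$ in directions $\sigma_e$ can be transferred to the joint density of the $\zeta_e$. The derivatives of that density have bounded $L^1$ norms, so the resulting function of $\xi$ has Lipschitz constant at most $C\ell h^{-d(n-1)}$ near $\Pi\mu$. The last derivative contributes a factor $\|\sigma_e\|\le h$. Altogether we get the bound $C\ell h^{1-|\be|-d(n-1)}$, and $|\be|+d(n-1)\le w(|\be|)$.
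\end{proof}

\subsection{Construction of the extension}\quad

\begin{proof}[Proof of Theorem \ref{whitney} (i) and (iii)]
With $h=2^{-j}$, set
$$
V_j=\sum_{i=1}^s(-1)^{i+1}\binom si A_iG\ .
$$
The $s$-th differences of $T_b$ vanish, so the same combination of the $A_iT_b$ equals $T_b\circ\Pi$. Hence $V_j-T_b$ is the sum of $T_b\circ\Pi-T_b$ and a combination of the $A_i(G-T_b)$. We apply \eqref{projection} and Lemmas \ref{envelope} and \ref{smoothing}. For any fixed $C_2$, they give
\begin{equation}\label{Vj}
|D^\be(V_j-T_b)(\mu;y)|\le Ch^{s-w(|\be|)}
\end{equation}
whenever $b\in E$, $W(\mu,b)\le C_2h$ and $|\be|\le s$.

Next we construct cutoffs, using the operator $A_1$ and the constant $C_1$ which correspond to $s=1$. Let $\vartheta:\bR\to[0,1]$ be Lipschitz, equal to 1 on $[0,C_1]$ and to 0 on $[C_1+1,\infty)$. Set
$$
\chi_j=A_1\big[\vartheta\big(\dist(\cdot,E)/h\big)\big]\ .
$$
Then $\chi_j=1$ where $\dist(\mu,E)\le h$, and $\chi_j=0$ where $\dist(\mu,E)\ge2C_1h$. By Lemma \ref{smoothing}, $|D^\be\chi_j|\le Ch^{-w(|\be|)}$ for every $\be$.

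At a point of the support of $\chi_j$, apply \eqref{Vj} to $V_j$ and to $V_{j+1}$, with $b$ a nearest point of $E$. Since $w(l)+w(l')\le w(l+l')$, the Leibniz rule gives
\begin{equation}\label{term}
\|\chi_j(V_{j+1}-V_j)\|_k\le C\,2^{-j(s-w(k))}\qquad(k\le s)\ .
\end{equation}
If $s>w(k)$, the series
\begin{equation}\label{series}
U=V_1+\sum_{j\ge1}\chi_j(V_{j+1}-V_j)
\end{equation}
therefore converges in $C^k(\cP)$. Its partial sums coincide with the functions $V_j$ in neighbourhoods of $E$. By \eqref{Vj} with $\mu=b$, we conclude that $D^\be U(b;\cdot)=D^\be T_b(b;\cdot)$ for $b\in E$ and $|\be|\le k$. This proves (i).

For a field of infinite order, let $T_b^s$ and $V_j^s$ correspond to the truncation of order $s$. By (W1) and \eqref{multilinear}, the difference $T_b^{s+1}-T_b^s$ also satisfies the bound in \eqref{Vj}. So \eqref{term} holds for both $V^s_{j+1}-V_j^s$ and $V^{s+1}_{j+1}-V_j^s$. Let $C(s)$ be a constant which is valid in these estimates, and in \eqref{Vj} with $\mu=b$, for all orders up to $s$.

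Choose positive integers $s_j\to\infty$ such that $s_j\le s_{j+1}\le s_j+1$, and $C(s_j)\le2^j$ for large $j$. Form the series \eqref{series} with $V_j=V_j^{s_j}$. Its terms are cylinder functions, and for large $j$ the $j$-th one has $C^k$ norm at most $2^{-j(s_j-w(k)-1)}$. So it converges in every $C^k(\cP)$. As before, the sum has the prescribed derivatives on $E$.
\end{proof}

\subsection{Necessity of the loss}\label{counter}\quad

\begin{proof}[Proof of Theorem \ref{whitney} (ii)]
Choose a nonzero function $\phi\in C_c^\infty\big((0,1)^d\big)$ with $\int\phi=0$, such that $g=\de_1\phi$ satisfies $(k+1)|g|\le1$. In this proof the constants also depend on $\phi$. For $h=2^{-j}$ and each of the $h^{-d}$ nodes $c$, set $\phi_c(y)=\phi\big((y-c)/h\big)$ and $g_c=h\,\de_1\phi_c$. For $z=(z_c)$ with $0\le z_c\le k+1$, consider the probability measure
$$
\nu_z=\Big(1+\sum_cz_cg_c\Big)dy\ .
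$$
There are constants $c_0,C>0$ such that
\begin{equation}\label{l1}
c_0h^{d+1}\sum_c|z_c-z'_c|\le W(\nu_z,\nu_{z'})\le Ch^{d+1}\sum_c|z_c-z'_c|\ .
\end{equation}
The lower bound is obtained with the test functions $h\sum_c\pm g_c$, and the upper bound by integration by parts.

Let $O_h$ be the set of the $\nu_z$ for which all the $z_c$ are odd integers in $[1,k+1]$. Let $P_h$ be the corresponding set with even integers. By \eqref{l1}, these two finite sets are at distance at least $c_0h$ from each other. Their points are at distance between $c_0h$ and $C'h$ from the Lebesgue measure $\nu_0$.

Let $h$ range over the positive powers of a dyadic number $\la\le\min\{\frac12,\frac{c_0}{2C'}\}$, and set
$$
E=\{\nu_0\}\cup\bigcup_h(O_h\cup P_h)\ .
$$
This set is closed, and each $P_h$ is at distance at least $c_0h/2$ from the rest of $E$. Put $f_0=h^s$ on $P_h$, $f_0=0$ elsewhere on $E$, and $f_n=0$ for $n\ge1$. Then $|f_0(a)-f_0(b)|\le CW(a,b)^s$ on $E$, so this is a Whitney field of order $s$.

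Suppose that $U\in C^k(\cP)$ equals $f_0$ on $E$, and set $F(z)=U(\nu_z)$. Let $\be$ be the list consisting of $k$ copies of $(1,0,\dots,0)$. Integration by parts gives
$$
\de_{z_c}^kF(z)=(-h)^k\int_{X^k}D^\be U(\nu_z;y)\,\phi_c(y_1)\cdots\phi_c(y_k)\,dy\ .
$$
Since $D^\be U$ is uniformly continuous and $\int\phi_c=0$, this is $o(h^{(d+1)k})$ as $h\to0$, uniformly in $z$ and $c$.

Let $p_0$ be the probability measure which gives mass $2^{1-k}\binom ki$ to the point $i+1$ for each even $i\in[0,k]$. Define $p_1$ in the same way, with odd $i$. Integration against $p_1-p_0$ is a $k$-th difference, multiplied by $\pm2^{1-k}$.

The integral of $F$ is $0$ if all the $z_c$ are independent with law $p_0$, and it is $h^s$ if they all have law $p_1$. Changing the laws of the $h^{-d}$ coordinates one at a time, we obtain
$$
h^s\le h^{-d}\sup_{z,c}|\de_{z_c}^kF(z)|=o\big(h^{(d+1)k-d}\big)=o\big(h^{w(k)}\big)\ .
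$$
This is impossible when $s\le w(k)$.
\end{proof}

\begin{thebibliography}{CDLL}

\bibitem[ADR]{ADR} F. Astengo, B. Di Blasio, F. Ricci, {\it Gelfand transforms of polyradial Schwartz functions on the Heisenberg group}, J. Funct. Anal. 251 (2007).

\bibitem[Bar]{Bar} G. Barban\c con, {\it Th\'eor\`eme de Newton pour les fonctions de classe $C^r$}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).

\bibitem[Ber]{Ber} C. Bertucci, {\it Analysis on spaces of measures}, arXiv:2607.19939.

\bibitem[CCL]{CCL} C. Chen, Z. Chen, J. Lu, {\it Representation theorem for multivariable totally symmetric functions}, arXiv:2211.15958.

\bibitem[CD]{CD} R. Carmona, F. Delarue, {\it Probabilistic Theory of Mean Field Games with Applications I, II}, Springer, 2018.

\bibitem[CDJS]{CDJS} P. Cardaliaguet, S. Daudin, J. Jackson, P. E. Souganidis, {\it An algebraic convergence rate for the optimal control of McKean--Vlasov dynamics}, SIAM J. Control Optim. 61 (2023).

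\bibitem[CDLL]{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, {\it The Master Equation and the Convergence Problem in Mean Field Games}, Ann. of Math. Studies 201, Princeton, 2019.

\bibitem[Ch]{Ch} A. Chang, {\it The Whitney extension theorem in high dimensions}, arXiv:1508.01779.

\bibitem[CSS]{CSS} G. Cavagnari, G. Savar\'e, G. E. Sodini, {\it Extension of monotone operators and Lipschitz maps invariant for a group of isometries}, arXiv:2305.04678.

\bibitem[CST]{CST} J.-F. Chassagneux, L. Szpruch, A. Tse, {\it Weak quantitative propagation of chaos via differential calculus on the space of measures}, Ann. Appl. Probab. 32 (2022).

\bibitem[FRY]{FRY} V. Fischer, F. Ricci, O. Yakimova, {\it Nilpotent Gelfand pairs and spherical transforms of Schwartz functions III. Isomorphisms between Schwartz spaces under Vinberg's condition}, arXiv preprint, 2012.

\bibitem[Gl]{Gl} G. Glaeser, {\it Fonctions compos\'ees diff\'erentiables}, Ann. of Math. 77 (1963).

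\bibitem[GM]{GM} W. Gangbo, A. R. M\'esz\'aros, {\it Global well-posedness of master equations for deterministic displacement convex potential mean field games}, arXiv:2004.01660.

\bibitem[HM]{HM} P. Hall, M. A. Martin, {\it On bootstrap resampling and iteration}, Biometrika 75 (1988).

\bibitem[Li]{Li} P.-L. Lions, lectures at the Coll\`ege de France, 2007--2008.

\bibitem[LN]{LN} J. R. Lee, A. Naor, {\it Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005).

\bibitem[McS]{McS} E. J. McShane, {\it Extension of range of functions}, Bull. Amer. Math. Soc. 40 (1934).

\bibitem[MZ]{MZ} C. Mou, J. Zhang, {\it Wellposedness of second order master equations for mean field games with nonsmooth data}, arXiv:1903.09907.

\bibitem[Ro]{Ro} G.-C. Rota, {\it On the foundations of combinatorial theory I. Theory of M\"obius functions}, Z. Wahrscheinlichkeitstheorie verw. Gebiete 2 (1964).

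\bibitem[Sch]{Sch} G. W. Schwarz, {\it Smooth functions invariant under the action of a compact Lie group}, Topology 14 (1975).

\bibitem[Sy]{Sy} J. Sylvester, {\it On the differentiability of $O(n)$ invariant functions of symmetric matrices}, Duke Math. J. 52 (1985).

\bibitem[We]{We} J. C. Wells, {\it Differentiable functions on Banach spaces with Lipschitz derivatives}, J. Differential Geom. 8 (1973).

\bibitem[Wh]{Wh} H. Whitney, {\it Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934).

\bibitem[YH]{YH} B. Yardim, N. He, {\it Exploiting approximate symmetry for efficient multi-agent reinforcement learning}, arXiv:2408.15173.

\bibitem[ZB]{ZB} A. Zweig, J. Bruna, {\it A functional perspective on learning symmetric functions with neural networks}, arXiv:2008.06952.

\end{thebibliography}

\end{document}
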